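\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\Hyp}{{\mathbb H}^2}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\PML}{{\mathcal{PML}}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\QI}{\operatorname{QI}}
\newcommand{\Comm}{\operatorname{Comm}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Teich}{\operatorname{Teich}}
\newcommand{\til}{\widetilde}

\begin{document}

\title{Quasi-isometric Rigidity of Geometric Free-by-Free Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the extension of a punctured surface group by a Schottky group of mapping classes is quasi-isometrically rigid. This follows from a stronger fact: such an extension has finite index in the homeomorphism group of its Bowditch boundary.
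\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $S$ be a punctured hyperbolic surface of finite area, and let $H=\pi_1(S)$. Let $Q\subset\Mod(S)$ be a Schottky group, i.e.\ a free convex cocompact subgroup of rank at least two. The extension $G=H\rtimes Q$ is a relatively hyperbolic free-by-free group, and we write $\partial G$ for its Bowditch boundary. We have three goals: \\
1) To prove for these groups the quasi-isometric rigidity and classification theorems that Farb and Mosher \cite{fm-sbf} proved for closed surfaces (Theorem \ref{main}). \\
2) To show that the rigidity is already topological: every homeomorphism between two such boundaries comes from a commensuration (Theorem \ref{toprigid}). \\
3) To make the classification explicit for the groups $F_2\rtimes Q$ with $Q\subset SL_2(\Z)$ (Corollary \ref{torus}).

\smallskip

Farb and Mosher proposed the study of the asymptotic geometry of surface group extensions as a general problem. Their results were carried to other quotient groups by Mosher \cite{mosher-fiber}, Margolis \cite{margolis}, and Dowdall, Durham, Leininger and Sisto \cite{ddls}, always with $S$ closed. The arguments of \cite{fm-sbf,margolis} begin by showing that quasi-isometries preserve fibers, and for this they need the fiber to satisfy Poincar\'e duality. A free group of rank at least two does not. As far as we know, the punctured case has been open even for the once-punctured torus.

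Our substitute is a `lifting Theorem', Theorem \ref{lift}. The Cannon-Thurston map presents $\partial G$ as a quotient of the circle at infinity of $H$ by a Cantor set of ending laminations. We show that the local cohomology of $\partial G$ remembers this circle, so that every homeomorphism of $\partial G$ lifts to it. The lift has to permute the laminations, and few homeomorphisms of the circle do so. Here is the resulting statement.

\smallskip

\noindent{\bf Theorem \ref{main}:} {\it Let $G=H\rtimes Q$ and $G'=H'\rtimes Q'$ be extensions of punctured surface groups by Schottky groups.
\begin{enumerate}
\item The natural maps $\Comm(G)\to\QI(G)\to\Homeo(\partial G)$ are isomorphisms, and $G$ embeds in these groups with finite index.
\item The following are equivalent: $\partial G$ and $\partial G'$ are homeomorphic; $G$ and $G'$ are quasi-isometric; $G$ and $G'$ are abstractly commensurable.
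\item Every finitely generated group quasi-isometric to $G$ has a homomorphism to $\QI(G)$ with finite kernel and finite index image.
\end{enumerate}}

\smallskip

Hyperbolic groups whose boundaries have no exotic homeomorphisms were first constructed by Kapovich and Kleiner \cite{kk}, by gluing manifolds. They also showed that this never happens for a nonelementary hyperbolic group with boundary of dimension at most one. So the topological part of the theorem is false for hyperbolic free-by-free groups, and we prove nothing about those. The rank of $Q$ also matters. If $Q$ is cyclic, then $\partial G$ is a 2-sphere, and the quasi-isometries of $G$ are described by Schwartz \cite{schwartz}.

\section{Background}

\subsection{Schottky Groups and their Extensions}

Throughout, $S=\Hyp/H$ is an oriented hyperbolic surface of finite area with at least one puncture. We use the Klein model $\D=\Hyp\cup S^1$, in which geodesics are straight segments. The parabolic fixed points of $H$ are called {\bf cusps}.

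Let $\MM(S)$ be the normalizer of $H$ in $\Homeo(S^1)$. It is the group of type-preserving automorphisms of $H$, and the Dehn-Nielsen-Baer theorem gives an exact sequence
$$1\to H\to\MM(S)\to\Mod^\pm(S)\to1 .$$
For $Q\subset\Mod(S)$, the {\bf extension} of $H$ by $Q$ is the preimage $G$ of $Q$ in $\MM(S)$. Thus $G$ is a group of orientation-preserving homeomorphisms of $S^1$.

\begin{defn}
A {\bf Schottky group} is a free subgroup $Q\subset\Mod(S)$ of finite rank at least two whose orbits in $\Teich(S)$ are quasiconvex.
\end{defn}

We fix a Schottky group $Q$ with extension $G$, and let $C$ be the Cantor set $\partial Q$. We assume that $Q$ fixes each puncture. This can be arranged by passing to a finite index subgroup, which does not affect Theorem \ref{main}. Primes denote the corresponding objects for a second pair $(S',Q')$.

\begin{theorem}[Farb-Mosher \cite{fm-cc}, Kent-Leininger \cite{kl}]\label{cc}
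There is a $Q$-equivariant embedding $C\to\PML(S)$ whose image consists of minimal, filling, uniquely ergodic laminations. Any two distinct points of the image are the directions of a Teichm\"uller geodesic, and $Q$ acts cocompactly on the union of these geodesics.
\end{theorem}

\subsection{Ending Laminations}

For $\xi\in C$, let $\lambda_\xi\subset\Hyp$ be the lift of the support of the corresponding lamination. Distinct points of $C$ give distinct laminations. We use the following standard facts \cite{cb,ceg}.

\begin{itemize}
\item All the $\lambda_\xi$ project into one compact subset of $S$. No leaf is isolated, and every half-leaf of $\lambda_\xi$ projects to a ray that accumulates exactly on the projection of $\lambda_\xi$.
\item A complementary region of $\lambda_\xi$ is a finite-sided ideal polygon or a {\bf crown}. There is one crown for each cusp $u$. Its vertices form a bi-infinite sequence that converges to $u$ from both sides and falls into finitely many orbits of the stabilizer $H_u$.
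\item Two distinct leaves of $\lambda_\xi$ share an endpoint only if they are adjacent sides of a complementary region.
\item If $\xi_n\to\xi$, then every leaf of $\lambda_\xi$ is a limit of leaves of $\lambda_{\xi_n}$.
\end{itemize}

A leaf is {\bf ordinary} if it is not a side of a complementary region. There are only countably many sides, so every leaf is a limit of ordinary leaves.

\begin{defn}
The {\bf $\xi$-cells} are the closures in $\D$ of the complementary regions and of the ordinary leaves of $\lambda_\xi$, together with the remaining points of $S^1$. For $\alpha,\beta\in S^1$ we write $\alpha\sim_\xi\beta$ if they lie in the same $\xi$-cell. A {\bf $\xi$-chord} is a geodesic whose endpoints satisfy $\alpha\sim_\xi\beta$.
\end{defn}

The $\xi$-cells partition $\D$, and each is the convex hull of its intersection with $S^1$. A geodesic is a $\xi$-chord if and only if it crosses no leaf of $\lambda_\xi$.

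\begin{lemma}\label{closed}
\begin{enumerate}
\item The set $\{(\alpha,\beta,\xi):\alpha\sim_\xi\beta\}$ is closed in $S^1\times S^1\times C$.
\item If $\alpha$ is not a cusp, then its $\sim_\xi$-class is nontrivial for at most one $\xi$. Such a $\xi$ is called the {\bf label} of $\alpha$. Fixed points of hyperbolic elements of $H$ have no label.
\item A geodesic is a $\xi$-chord for at most one $\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
If a geodesic crosses a leaf of $\lambda_\xi$, then nearby geodesics cross a leaf of $\lambda_\eta$ for all $\eta$ near $\xi$. This gives (1). Suppose that $\alpha$ is not a cusp and has a nontrivial $\sim_\xi$-class. Then $\alpha$ is an endpoint of a leaf, so any ray ending at $\alpha$ projects to a ray that accumulates exactly on the projection of $\lambda_\xi$. This gives (2). A chord has at most one cusp among its endpoints, so (3) follows.
\end{proof}

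Let $\sim$ be the equivalence relation generated by all the $\sim_\xi$. By Lemma \ref{closed}(2), its classes are of three kinds: \\
a) single points, which we call {\bf simple}; \\
b) the endpoints of an ordinary leaf, or the vertices of a finite-sided polygon, of a single $\lambda_\xi$; \\
c) for each cusp $u$, the set $K_u=\bigcup_\xi K_{u,\xi}$, where $K_{u,\xi}$ is the $\sim_\xi$-class of $u$.

By the same lemma, simple points are dense and all classes are closed. Hence all classes are nowhere dense.

\begin{lemma}\label{const}
Let $F$ be a continuous function from the space of leaves of $\lambda_\xi$ to a totally disconnected space. If $F$ takes equal values on leaves with a common endpoint, then $F$ is constant.
\end{lemma}

\begin{proof}
All sides of a complementary region have the same value, so $F$ defines a function on $\Hyp$ that is constant on cells. Let $x$ lie on a leaf $\ell$. A point near $x$ lies on a leaf near $\ell$, or in a complementary region with a side near $\ell$. Hence this function is continuous, and $\Hyp$ is connected.
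\end{proof}

\subsection{Relative Hyperbolicity and Cannon-Thurston Maps}

For a cusp $u$, the stabilizer $G_u$ is a central extension of the free group $Q$ by $H_u$. So $G_u\cong\Z\times Q$.

\begin{theorem}[Mj-Sardar \cite{ms}, Mj-Pal \cite{mp}]\label{ct}
The group $G$ is hyperbolic relative to the subgroups $G_u$. The inclusion of $H$ in $G$ extends continuously to a Cannon-Thurston map $c:S^1\to\partial G$.
\end{theorem}

The first assertion is from \cite{ms}; see also \cite[Theorem 1.3]{mr}. The second is the main theorem of \cite{mp}, applied to $G$ as a tree of copies of $H$ over the Cayley tree of $Q$. Here the edge maps are type-preserving automorphisms, and the maximal cone-subtrees of horosphere-like sets are the peripheral cosets of $G$.

Recall that $G$ acts on $\partial G$ as a minimal convergence group, and that each point is conical or bounded parabolic \cite{bow-relhyp}. If $h_n\in H$ tends to $\alpha\in S^1$ and $g\in G$, then $gh_ng^{-1}$ tends to $g\alpha$ in $S^1$ and to $g\,c(\alpha)$ in $\partial G$. So $c$ is $G$-equivariant, and hence onto. Its fibers are nowhere dense. Indeed, if $c$ were constant on an open arc, it would be constant on each of the $H$-translates of this arc, and these cover $S^1$.

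\begin{prop}\label{qi}
\begin{enumerate}
\item A quasi-isometry $\Phi:G\to G'$ induces a homeomorphism $\partial\Phi:\partial G\to\partial G'$. This assignment respects composition, and is unchanged if $\Phi$ is moved a bounded distance.
\item For every $L$ there is $D$ such that an $(L,L)$-quasi-isometry $\Phi:G\to G$ with $\partial\Phi=\mathrm{id}$ moves no point more than $D$.
\end{enumerate}
\end{prop}

\begin{proof}
The asymptotic cones of $\Z\times Q$ have no cut points. By Dru\c tu-Sapir \cite{ds} (see also \cite{bdm}), $\Phi$ therefore takes each peripheral coset to within Hausdorff distance $M$ of a unique peripheral coset, where $M$ depends only on the groups and the constants of $\Phi$. The resulting bijection of parabolic points extends to a homeomorphism of Bowditch boundaries \cite{groff,mackay-sisto}. Parabolic points are dense, so (1) follows.

For (2), fix a peripheral subgroup $P$ and $s\in G\setminus P$. For every $g$, the point $\Phi(g)$ is uniformly close to both $gP$ and $gsP$. Thus $g^{-1}\Phi(g)$ lies in the intersection of fixed neighborhoods of $P$ and $sP$, which is finite.
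\end{proof}

\section{Lifting Theorem and Rigidity}

\subsection{Point Preimages}

We first identify the fibers of $c$. For hyperbolic extensions the corresponding description is due to Mitra \cite{mitra-el}, and for a single punctured surface bundle to Bowditch \cite{bow-ct}. Cannon-Thurston laminations of punctured surface bundles are also studied by Mj and Rafi \cite{mr}. We give a dynamical proof of the exact statement needed here.

\begin{lemma}\label{cross}
Let $g_n$ be distinct elements of $G$, with images $q_n\in Q$. After passing to a subsequence, $g_n$ converges pointwise on $S^1$ to a map $\phi$, and the following hold.
\begin{enumerate}
\item There are $\sim$-classes $K^-$ and $K^+$ such that every accumulation point of a sequence $(\alpha_n,g_n\alpha_n)$ lies in $(K^-\times S^1)\cup(S^1\times K^+)$.
\item If $q_n\to\xi\in C$, then $\phi$ maps a dense subset of $S^1$ into one $\sim_\xi$-class.
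\end{enumerate}
\end{lemma}

\begin{proof}
By Helly's selection theorem, we may assume that $g_n\to\phi$ and $g_n^{-1}\to\psi$ pointwise. If $q_n$ has a constant subsequence, then (1) follows from the convergence property of the Fuchsian group $H$. So assume that $q_n\to\xi$ and $q_n^{-1}\to\eta$. Then $q_n\zeta\to\xi$ for every $\zeta\in C\setminus\{\eta\}$.

Choose distinct $\zeta,\zeta'\in C\setminus\{\eta\}$. By Lemma \ref{closed}(1), $\phi$ maps each $\sim_\zeta$-class and each $\sim_{\zeta'}$-class into a $\sim_\xi$-class. For a leaf $\ell$ of $\lambda_\zeta$ or $\lambda_{\zeta'}$, let $F(\ell)$ be the $\xi$-cell that contains the $\phi$-images of its endpoints. If two such leaves $\ell,\ell'$ cross, then the segments $g_n\ell$ and $g_n\ell'$ meet, and so do their possibly degenerate limits in $\D$. Hence $F(\ell)=F(\ell')$.

By Lemma \ref{closed}(3), every leaf $\ell$ of $\lambda_\zeta$ crosses some leaf of $\lambda_{\zeta'}$, and the leaves near $\ell$ cross it too. So $F$ is locally constant on the leaves of $\lambda_\zeta$. By Lemma \ref{const} it is constant. The endpoints of these leaves form a dense set $X\subset S^1$, which proves (2).

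Let $K^+$ be the $\sim$-class containing $\phi(X)$. In the same way, $\psi$ maps a dense set $X^-$ into a $\sim$-class $K^-$. Suppose that $\alpha_n\to\alpha\notin K^-$ and $g_n\alpha_n\to\beta\notin K^+$ along a subsequence. Choose a closed arc $I$ that has $\alpha$ in its interior, misses $K^-$, and has its endpoints in $X$. The endpoints of $g_nI$ converge to points of $K^+$, so for large $n$ they avoid a fixed open arc $I'$ about $\beta$. Since $g_n\alpha_n\in I'\cap g_nI$, we get $I'\subset g_nI$ for large $n$ in the subsequence. For $\gamma\in I'\cap X^-$ this gives $\psi(\gamma)\in I\cap K^-$, a contradiction.
\end{proof}

\begin{prop}\label{fibers}
$c(\alpha)=c(\beta)$ if and only if $\alpha\sim\beta$.
\end{prop}

\begin{proof}
Fix $\xi\in C$. We first show that $c$ is constant on $\sim_\xi$-classes. Take $q_n\to\xi$, and take two crossing leaves $\ell,\ell'$ of two of our laminations. Since all leaves project into a compact part of $S$, there are lifts $g_n\in G$ of $q_n$ for which the points $g_n\ell\cap g_n\ell'$ stay in a compact subset of $\Hyp$. Pass to a subsequence as in Lemma \ref{cross}, such that also $g_n$ converges to a point $a\in\partial G$ on the complement of a point $r\in\partial G$. Then $\phi$ separates the endpoints of $\ell$, and it separates the endpoints of $\ell'$.

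Let $X$ be the dense set of Lemma \ref{cross}(2), with the closed nowhere dense set $c^{-1}(r)$ removed. Then $c\circ\phi=a$ on $X$. Suppose that $\phi$ takes a single value $v$ on $X$. Any two points $x,y\in S^1$ are separated by two points of $X$. Along a subsequence, $g_n$ shrinks one of the two arcs between these points to $v$, so $\phi(x)=v$ or $\phi(y)=v$. This is impossible, since $\ell$ and $\ell'$ each have an endpoint at which $\phi\neq v$. Hence $c$ identifies the endpoints of some $\xi$-chord.

This chord is asymptotic to a leaf, so every leaf of $\lambda_\xi$ is a limit of its $H$-translates. Therefore $c$ identifies the endpoints of every leaf. It follows that $c$ is constant on the vertices of each complementary region and, by continuity, on each $K_{u,\xi}$. Thus $\alpha\sim\beta$ implies $c(\alpha)=c(\beta)$.

For the converse we adapt the usual argument for equivariant maps between convergence actions (cf.\ \cite{moy,jklo}). Let $z\in\partial G$ be conical. There are $g_n\in G$ and points $a\ne b$ with $g_nz\to a$, and $g_ny\to b$ for all $y\neq z$. Apply Lemma \ref{cross}. Testing on a point outside $K^-\cup c^{-1}(z)$ shows that $c(K^+)=\{b\}$. A point of $c^{-1}(z)\setminus K^-$ would then give $a=b$. So $c^{-1}(z)\subset K^-$.

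Now let $z$ be the parabolic point fixed by $G_u$, so that $z=c(u)$. Suppose that $\alpha\in c^{-1}(z)\setminus K_u$. Choose $\alpha_n\to\alpha$ with $c(\alpha_n)\ne z$. As $z$ is bounded parabolic, there are $g_n\in G_u$ such that $g_nc(\alpha_n)$ stays in a compact subset of $\partial G\setminus\{z\}$. Since $c(\alpha_n)\to z$, we may assume that the $g_n$ are distinct, and apply Lemma \ref{cross}.

The set of accumulation points in Lemma \ref{cross}(1) projects onto both factors. It is invariant under $t\times t$, where $t$ generates $H_u$, because $t$ is central in $G_u$. If $tK^-\neq K^-$, then these two classes are disjoint, and we get $S^1=K^+\cup t^{-1}K^+$. This is impossible, as classes are nowhere dense. So the closed set $K^-$ is $t$-invariant and contains $u$, i.e.\ $K^-=K_u$. By symmetry $K^+=K_u$. Hence $g_n\alpha_n$ accumulates only in $K_u$, and $g_nc(\alpha_n)\to z$. This is a contradiction.
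\end{proof}

\subsection{The Lifting Theorem}

We indicate the idea before giving the proof. Cannon and Thurston \cite{ct} obtain the 2-sphere from two disks glued along their boundary, by collapsing a lamination in each disk. In the same way, $\partial G$ is obtained from a Cantor set of disks glued along one circle. Near a point $\alpha$ of this circle, the space looks like a book with a Cantor set of pages, and it carries a group of compactly supported 2-dimensional cohomology classes. This group does not change as $\alpha$ slides along the circle.

Suppose that $\alpha$ and $\beta$ are the ends of a leaf of $\lambda_\xi$. They have the same image in $\partial G$, but near that image their two books are joined only through pages close to $\xi$. Any two other pages form a sphere in which the two books are still apart, so the two groups differ. Thus cohomology can tell whether a sequence in $\partial G$ approaches the point $c(\alpha)=c(\beta)$ through $\alpha$ or through $\beta$. We now make this precise.

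\smallskip

Let $J$ be the quotient of $\D\times C$ obtained by collapsing $\{\alpha\}\times C$ to a point for each $\alpha\in S^1$. It is a compact metrizable space containing $S^1$. Extend $c$ to a map $\bar c:J\to\partial G$ by setting $\bar c(x,\xi)=c(\alpha)$, where $\alpha$ is any point of $S^1$ in the $\xi$-cell of $x$.

\begin{lemma}\label{cell-like}
The map $\bar c$ is continuous and has contractible fibers. If $\alpha$ is simple, then the fiber through $\alpha$ is $\{\alpha\}$.
\end{lemma}

\begin{proof}
Let $(x_n,\xi_n)\to(x,\xi)$. Each $x_n$ is a convex combination of three points of $S^1$ in its $\xi_n$-cell. Along a subsequence these converge to three points, which lie in one $\xi$-cell by Lemma \ref{closed}(1). This cell contains $x$, and continuity follows.

By Proposition \ref{fibers}, a fiber meets $S^1$ in a $\sim$-class. For a simple point, the fiber is that point. For a class of kind (b), it is a single convex cell in a single disk. For $K_u$, it is the image of the compact set
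$$\{(x,\xi): x \text{ lies in the $\xi$-cell of } u\}.$$
By Lemma \ref{closed}(2), the only identification made on this set is the collapse of $\{u\}\times C$. So the straight-line contraction to $u$ descends to the fiber.
\end{proof}

We use compactly supported \v Cech cohomology with coefficients in $\Z/2$. It is covariant for inclusions of open sets and contravariant for inclusions of closed sets, and these two kinds of maps commute. For an open set $U\subset\partial G$, put $\til U=\bar c^{\,-1}(U)$. By Lemma \ref{cell-like} and the Vietoris-Begle theorem \cite{bredon}, $\bar c$ identifies $H^2_c(U)$ with $H^2_c(\til U)$, compatibly with inclusions.

A {\bf cap} is a subset $B\subset\D$ consisting of an open half-plane $B^\circ$ and the open arc of $S^1$ that bounds it. Let $\widehat B$ be the image of $B\times C$ in $J$. For $\alpha\in S^1$, the open sets $\widehat B$ with $\alpha\in B$ form a neighborhood basis of $\alpha$ in $J$. There is an exact sequence
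$$H^2_c(B^\circ\times C)\to H^2_c(\widehat B)\to H^2_c(B\cap S^1)=0,$$
whose first term is the group of locally constant functions $v:C\to\Z/2$. We draw two conclusions.
\begin{enumerate}
\item[(i)] If $B_1\subset B_2$ are caps, then $H^2_c(\widehat B_1)\to H^2_c(\widehat B_2)$ is onto.
\item[(ii)] For $\xi\neq\eta$, let $\Sigma_{\xi\eta}\subset J$ be the 2-sphere formed by the disks over $\xi$ and $\eta$. Then $\widehat B\cap\Sigma_{\xi\eta}$ is an open disk, and the restriction $H^2_c(\widehat B)\to H^2_c(\widehat B\cap\Sigma_{\xi\eta})=\Z/2$ is nonzero. Indeed, it sends the class of $v$ to $v(\xi)+v(\eta)$.
\end{enumerate}

For $\alpha\in c^{-1}(U)$, choose a cap $B\ni\alpha$ with $\widehat B\subset\til U$, and define
$$M_\alpha(U)=\operatorname{image}\big(H^2_c(\widehat B)\to H^2_c(\til U)=H^2_c(U)\big).$$
By (i), this subgroup does not depend on $B$.

\begin{lemma}\label{local}
\begin{enumerate}
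\item $M_\alpha(U)$ is a locally constant function of $\alpha\in c^{-1}(U)$.
\item If $\alpha$ is simple, then $M_\alpha(U)$ is the intersection of the images of the maps $H^2_c(V)\to H^2_c(U)$, over all open $V$ with $c(\alpha)\in V\subset U$. In particular it depends only on the topology of the pair $(U,c(\alpha))$.
\item If $\alpha\neq\beta$ and $c(\alpha)=c(\beta)$, then $M_\alpha(U)\neq M_\beta(U)$ for some open neighborhood $U$ of $c(\alpha)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The same cap serves for all points near $\alpha$.

(2) Every $\til V$ contains some $\widehat B$ with $\alpha\in B$, so each image contains $M_\alpha(U)$. Conversely, fix a cap $B\ni\alpha$ with $\widehat B\subset\til U$. The fiber of $\bar c$ through $\alpha$ is $\{\alpha\}$, so $\til V\subset\widehat B$ for small $V$. For such $V$ the image lies in $M_\alpha(U)$.

(3) Let $z=c(\alpha)$ and $K=c^{-1}(z)$. The class $K$ contains at most one cusp, so we may assume that $\alpha$ is not a cusp. Choose distinct $\xi,\eta\in C$, both different from the label of $\alpha$. Put $\Sigma=\Sigma_{\xi\eta}$ and $F=\bar c^{\,-1}(z)\cap\Sigma$.

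If $K$ is finite, then $F=K$. If $K=K_u$, then $F$ is the union of $K$ with the $\xi$-cell and the $\eta$-cell of $u$, and neither of these closed cells contains $\alpha$. In both cases $F$ agrees near $\alpha$ with the totally disconnected set $K$. So $F=F_1\sqcup F_2$, with $F_1,F_2$ compact, $\alpha\in F_1$ and $\beta\in F_2$. Choose disjoint open sets $Y_i\supset F_i$ in $\Sigma$, and let
$$U=\partial G\setminus\bar c\big(\Sigma\setminus(Y_1\cup Y_2)\big).$$
Then $z\in U$ and $\til U\cap\Sigma\subset Y_1\cup Y_2$. Hence $Y=\til U\cap Y_1$ is closed in $\til U$ and open in $\Sigma$, and we have a homomorphism
$$H^2_c(\til U)\to H^2_c(Y)\to H^2(\Sigma)=\Z/2 .$$
For a small cap $B$ about $\alpha$ we have $\widehat B\cap\Sigma\subset Y$, so by (ii) this homomorphism is nonzero on $M_\alpha(U)$. For a small cap $B$ about $\beta$ we have $\widehat B\cap Y=\emptyset$, so it vanishes on $M_\beta(U)$.
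\end{proof}

\begin{theorem}\label{lift}
For every homeomorphism $f:\partial G\to\partial G'$ there is a unique homeomorphism $\til f:S^1\to S^1$ with $c'\circ\til f=f\circ c$.
\end{theorem}

\begin{proof}
For each $n$, the set of $z\in\partial G$ with $\operatorname{diam}c^{-1}(z)\ge1/n$ is closed. It is nowhere dense, because simple points are dense. The same holds in $\partial G'$. By Baire's theorem, the points $z$ for which both $c^{-1}(z)$ and $c'^{-1}(f(z))$ are singletons form a dense set $Z_0\subset\partial G$.

Let $\Theta=c^{-1}(Z_0)$ and $\Theta'=c'^{-1}(f(Z_0))$. Every open arc contains a simple point, and hence contains the preimage of a nonempty open subset of $\partial G$. So $\Theta$ is dense in $S^1$, and likewise $\Theta'$. Let $\til f:\Theta\to\Theta'$ be the bijection $c'^{-1}\circ f\circ c$.

Let $\alpha_n\in\Theta$ converge to $\alpha\in S^1$. We claim that $\til f(\alpha_n)$ converges. Otherwise it has distinct accumulation points $\alpha'$ and $\beta'$, both lying over $f(c(\alpha))$. By Lemma \ref{local}(3), there is a neighborhood $U'$ of $f(c(\alpha))$ with $M_{\alpha'}(U')\neq M_{\beta'}(U')$. Put $U=f^{-1}(U')$.

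By Lemma \ref{local}(1), $M_{\alpha_n}(U)=M_\alpha(U)$ for all large $n$. By Lemma \ref{local}(2), the isomorphism $H^2_c(U)\cong H^2_c(U')$ given by $f$ takes $M_{\alpha_n}(U)$ to $M_{\til f(\alpha_n)}(U')$. So the latter subgroup is independent of $n$ for large $n$. But by Lemma \ref{local}(1) again, it equals each of $M_{\alpha'}(U')$ and $M_{\beta'}(U')$ infinitely often. This contradiction proves the claim.

Hence $\til f$ extends continuously to $S^1$. So does its inverse, by the same argument, and the two extensions are mutually inverse. The identity $c'\circ\til f=f\circ c$ and uniqueness both follow from the density of $\Theta$.
\end{proof}

\begin{cor}\label{permute}
The lift $\til f$ takes cusps to cusps. There is a bijection $\xi\mapsto\xi'$ from $C$ to $C'$ such that $\til f$ takes the leaves of $\lambda_\xi$ onto the leaves of $\lambda'_{\xi'}$.
\end{cor}

\begin{proof}
The map $\til f$ takes $\sim$-classes to $\sim'$-classes. The classes with exactly two points are the endpoint pairs of ordinary leaves. So $\til f$ takes ordinary leaves to ordinary leaves.

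Fix $\xi$, and let $\ell$ be any leaf of $\lambda_\xi$. Then $\til f(\ell)$ is a limit of leaves of laminations of the second family. By Lemma \ref{closed} it is an $F(\ell)$-chord for a unique $F(\ell)\in C'$, and $F$ is continuous. Moreover $\til f(\ell)$ projects into a compact subset of $S'$. So its endpoints are not cusps, and both have label $F(\ell)$. Hence $F$ agrees on leaves with a common endpoint.

As $C'$ is totally disconnected, Lemma \ref{const} shows that $F$ is a constant $\xi'$. Thus $\til f$ takes the ordinary leaves of $\lambda_\xi$, and therefore all its leaves, to leaves of $\lambda'_{\xi'}$. Applying this to $f^{-1}$ gives the second assertion. The first follows, since the cusps are exactly the points that lie in infinite classes and are not endpoints of leaves.
\end{proof}

\subsection{Homeomorphisms of the Boundary}

Let $A=\Homeo(\partial G)$. By Theorem \ref{lift} we may regard $A$ as the group of homeomorphisms of $S^1$ that permute the $\sim$-classes. It contains $G$, and by Corollary \ref{permute} it acts on $C$. Let $N$ be the normal subgroup of $A$ consisting of the elements that preserve the orientation of $S^1$ and act trivially on $C$. Thus $H\subset N$, and $N$ preserves each relation $\sim_\xi$.

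\begin{lemma}\label{free}
An element of $N$ that fixes a cusp and one other point of $S^1$ is the identity. Consequently, $H$ has finite index in $N$.
\end{lemma}

\begin{proof}
Let $a$ be such an element, with fixed set $F$. Let $v\in F$ be a cusp, and identify $S^1\setminus\{v\}$ with $\R$. For any $\xi$, the set $K_{v,\xi}\setminus\{v\}$ is discrete, unbounded in both directions, and $a$-invariant. The increasing map $a$ has a fixed point in $\R$, so it fixes this set pointwise. Therefore $F$ is infinite, and every cusp in $F$ is a limit of points of $F$ from both sides.

Suppose that $I$ is a component of $S^1\setminus F$, with endpoints $\alpha\ne\beta$. Neither endpoint is a cusp. Choose $\xi$ that is not the label of either one. Then the $\sim_\xi$-classes of $\alpha$ and $\beta$ are trivial, so the geodesic from $\alpha$ to $\beta$ crosses a leaf of $\lambda_\xi$. This leaf has endpoints $x\in I$ and $y\notin\overline I$.

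After exchanging $\alpha$ and $\beta$ if necessary, $a^nx\to\beta$ and $a^{-n}x\to\alpha$ as $n\to+\infty$. Also $a^{\pm n}y$ converges to a point $y^\pm\in F$. Lemma \ref{closed}(1) gives $y^+\sim_\xi\beta$ and $y^-\sim_\xi\alpha$. Hence $y^+=\beta$ and $y^-=\alpha$. So $y$ lies in a second component of $S^1\setminus F$ with endpoints $\alpha$ and $\beta$. Then $F=\{\alpha,\beta\}$, a contradiction. Thus $a$ is the identity.

Now fix $\xi$. We have shown that $N$ acts freely on the set of pairs $(u,\alpha)$, where $u$ is a cusp and $\alpha\in K_{u,\xi}\setminus\{u\}$. The subgroup $H$ has finitely many orbits on this set, and their number bounds $[N:H]$.
\end{proof}

\begin{theorem}\label{toprigid}
The group $G$ has finite index in $\Homeo(\partial G)$. For every homeomorphism $f:\partial G\to\partial G'$, conjugation by $\til f$ takes finite index subgroups of $G$ and $H$ onto finite index subgroups of $G'$ and $H'$ respectively.
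\end{theorem}

\begin{proof}
By Lemma \ref{free}, $N$ is finitely generated. Let $H_1$ be the intersection of the finitely many subgroups of $N$ of index $[N:H]$. Then $H_1$ has finite index in $H$ and is normal in $A$. Put $S_1=\Hyp/H_1$. We get $A\subset\MM(S_1)$, and hence
$$G/H_1\subset A/H_1\subset\Mod^\pm(S_1).$$

The finite cover $S_1\to S$ induces an embedding $\Teich(S)\to\Teich(S_1)$ that takes geodesics to geodesics. Let $W$ be the image of the union of geodesics in Theorem \ref{cc}. Then $G/H_1$ acts cocompactly on $W$. In particular, the geodesics making up $W$ stay in a thick part of $\Teich(S_1)$. By Masur's criterion \cite{masur}, their directions $\lambda_\xi/H_1$ are uniquely ergodic.

The group $A/H_1$ permutes the geodesic laminations $\lambda_\xi/H_1$. By unique ergodicity, it permutes the corresponding points of $\PML(S_1)$, and so it preserves $W$. Let $W_0\subset W$ be a compact set whose $G/H_1$-translates cover $W$. Every right coset of $G/H_1$ in $A/H_1$ contains an element $a$ with $aW_0\cap W_0\ne\emptyset$. There are finitely many such elements, since $\Mod^\pm(S_1)$ acts properly discontinuously. Hence $[A:G]<\infty$.

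Finally, $\til f$ conjugates $A$ to $A'$, and by Corollary \ref{permute} it conjugates $N$ to $N'$. The subgroups $G,G',H,H'$ have finite index in $A,A',N,N'$ respectively, which gives the second assertion.
\end{proof}

\subsection{Quasi-isometries}

We write $\QI(G)$ for the group of quasi-isometries of $G$ modulo bounded distance. We write $\Comm(G)$ for the group of isomorphisms between finite index subgroups of $G$, modulo agreement on a finite index subgroup. The passage from Theorem \ref{toprigid} to arbitrary groups quasi-isometric to $G$ is the standard one (cf.\ \cite{schwartz,fm-sbf}).

\begin{theorem}\label{main}
Let $G=H\rtimes Q$ and $G'=H'\rtimes Q'$ be extensions of punctured surface groups by Schottky groups.
\begin{enumerate}
\item The natural maps $\Comm(G)\to\QI(G)\to\Homeo(\partial G)$ are isomorphisms, and $G$ embeds in these groups with finite index.
\item The following are equivalent: $\partial G$ and $\partial G'$ are homeomorphic; $G$ and $G'$ are quasi-isometric; $G$ and $G'$ are abstractly commensurable.
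\item Every finitely generated group quasi-isometric to $G$ has a homomorphism to $\QI(G)$ with finite kernel and finite index image.
\end{enumerate}
\end{theorem}

\begin{proof}
Commensurable groups are quasi-isometric. So (2) follows from Proposition \ref{qi}(1) and Theorem \ref{toprigid}.

Let $a\in A$. By Theorem \ref{toprigid}, conjugation by $a$ is a commensuration of $G$. For each cusp $u$, it takes a finite index subgroup of $G_u$ to a finite index subgroup of $G_{au}$. So its boundary map agrees with $a$ on parabolic points, and hence everywhere. Thus $\Comm(G)\to A$ is onto.

If a commensuration $\theta$ has boundary map $f$, then $\theta(g)=fgf^{-1}$ in $A$ for all $g$ in the domain of $\theta$. So $\Comm(G)\to A$ is injective. The map $\QI(G)\to A$ is injective by Proposition \ref{qi}(2). Together with Theorem \ref{toprigid}, this proves (1).

For (3), note that $A$ is finitely generated and that $G\to A$ is a quasi-isometry. So Proposition \ref{qi} applies to quasi-isometries of $A$, and left translation by $a\in A$ has boundary map $a$. Let $\Psi:\Gamma\to A$ be a quasi-isometry from a finitely generated group, with coarse inverse $\overline\Psi$. The maps
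$$\Phi_\gamma(x)=\Psi(\gamma\,\overline\Psi(x)),\qquad\gamma\in\Gamma,$$
are quasi-isometries of $A$ with uniform constants, and $\rho(\gamma)=\partial\Phi_\gamma$ defines a homomorphism $\rho:\Gamma\to A$. By Proposition \ref{qi}(2), $\Phi_\gamma$ is uniformly close to left translation by $\rho(\gamma)$. Evaluating at $\Psi(1)$, we see that $\rho$ is at bounded distance from $\Psi$. So $\rho$ has finite kernel and finite index image.
\end{proof}

\subsection{Punctured Tori}

Let $S$ be the once-punctured torus. Then $H=F_2$, $\MM(S)=\Aut(F_2)$, $\Mod^\pm(S)=GL_2(\Z)$ and $\PML(S)=\R P^1$. The Schottky groups are the free subgroups of $SL_2(\Z)$ of finite rank at least two in which every nontrivial element is hyperbolic.

\begin{cor}\label{torus}
Let $Q,Q'\subset SL_2(\Z)$ be Schottky groups.
\begin{enumerate}
\item $F_2\rtimes Q$ and $F_2\rtimes Q'$ are quasi-isometric if and only if, for some $g\in GL_2(\Z)$, the group $gQg^{-1}\cap Q'$ has finite index in both $gQg^{-1}$ and $Q'$.
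\item $\QI(F_2\rtimes Q)$ is the preimage in $\Aut(F_2)$ of the stabilizer in $GL_2(\Z)$ of the limit set of $Q$.
\item The groups $F_2\rtimes Q$ with $Q$ of rank two form infinitely many quasi-isometry classes.
\end{enumerate}
\end{cor}

\begin{proof}
The complement of each of our laminations in $S$ is a once-punctured bigon. So the proof of Lemma \ref{free} gives $[N:H]\le2$. On the other hand, $N$ contains the preimage $\widehat H$ of $\{\pm I\}$ in $\Aut(F_2)$. Hence
$$N=\widehat H\cong\Z/2*\Z/2*\Z/2,$$
whatever $Q$ is, and $H$ is the only torsion-free subgroup of index two in this group.

It follows that the lift $\til f$ of any homeomorphism $\partial G\to\partial G'$ normalizes $H$, i.e.\ $\til f\in\Aut(F_2)$. By Corollary \ref{permute}, its image $g\in GL_2(\Z)$ takes the limit set of $Q$ to that of $Q'$. By Theorem \ref{toprigid}, $gQg^{-1}\cap Q'$ has finite index in both groups. This proves the forward direction of (1), and the converse is clear. Any element of $\Aut(F_2)$ whose image preserves the limit set of $Q$ permutes the $\sim$-classes, so (2) follows as well.

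By (1), the Hausdorff dimension of the limit set of $Q$ is a quasi-isometry invariant of $F_2\rtimes Q$. For independent hyperbolic matrices $a,b$ and large $n$, the group $\langle a^n,b^n\rangle$ is Schottky. The dimension of its limit set is positive and tends to zero as $n\to\infty$. This proves (3).
\end{proof}

\end{document}
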